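\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\im}{Im}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}

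\title[Unlikely intersections in codimension two]{Galois conjugation and unlikely intersections in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for general complete intersections of codimension two and large degree in $Y(1)^n$, for every $n$. Here ``general'' is a Zariski open condition on equations with coefficients in a given number field. The main input is a polynomial isogeny estimate that involves no height and holds up to Galois conjugation. We obtain it by combining G-functions with the theorem of Kolyvagin--Logachev.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

The Zilber--Pink conjecture predicts that a subvariety $V\subset Y(1)^n$ has only finitely many maximal atypical subvarieties. An atypical subvariety is a component of $V\cap S$, with $S$ special, whose dimension exceeds $\dim V+\dim S-n$. In codimension one this is the Andr\'e--Oort conjecture, proved by Pila \cite{Pil11}. In codimension two it concerns the intersections of $V$ with special curves. The analogue of this case in $\mathbb{G}_m^n$ is a theorem of Bombieri--Masser--Zannier \cite{BMZ07}. In $Y(1)^n$, work over $\Qb$ beyond Andr\'e--Oort has concentrated on curves $V$.

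Our main result holds in every dimension:

\begin{theorem}\label{mainthmzp}
Let $n\geq 3$, let $K$ be a number field, and let $D_1,D_2\geq 4^{n+1}n$. Let $F_1,F_2\in K[x_1,\ldots,x_n]$ be general polynomials of degrees $D_1,D_2$, and let $V\subset Y(1)^n$ be their zero set.

Then only finitely many points of $V(\CC)$ lie on special curves, and the Zilber--Pink conjecture holds for $V$.
\end{theorem}

The word ``general'' has its algebraic meaning. Write $\mathcal{B}$ for the affine space of coefficients. We require the tuple formed by the $[K:\Q]$ conjugates of $(F_1,F_2)$ to lie in a certain non-empty Zariski open subset of $\mathcal{B}^{[K:\Q]}$. For $K=\Q$ the theorem thus applies to every rational point of $\mathcal{B}$ outside a proper subvariety. There is no transcendence or congruence condition on the coefficients, and $V$ is not required to pass through any special point.

We deduce Theorem \ref{mainthmzp} from a statement about arbitrary subvarieties. Let $V\subset Y(1)^n$ be irreducible, defined over $\Qb$, and of codimension $r\geq1$. Let $\hat V$ be the union of its Galois conjugates. The \emph{rank} of an irreducible subvariety of a power of $Y(1)$ is the dimension of the smallest weakly special subvariety containing it. Equivalently, it is the number of non-constant coordinates, counted up to modular relations.

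\begin{definition}\label{defanomalous}
Let $\Gamma$ be an irreducible complex algebraic curve and let $\gamma_1,\ldots,\gamma_k:\Gamma\to\hat V$ be pairwise distinct non-constant morphisms, where $1\leq k\leq 2^n$. We call this tuple \textbf{anomalous} if the image of $\Gamma$ in $Y(1)^{nk}$ has rank at most $rk$. We write $V^\circ$ for the set of points of $V(\CC)$ that lie on no curve $\gamma_i(\Gamma)$ coming from an anomalous tuple.
\end{definition}

Since $\hat V^k$ has codimension $rk$, this is the notion of an anomalous curve from \cite{BMZ07}, applied to $\hat V^k$ away from the diagonals.

Let $\Sigma(V)$ be the set of $s\in V(\CC)$ having $\dim V+1$ coordinates that form a point of a special curve. In other words, among these $\dim V+1$ coordinates, the non-CM ones are pairwise isogenous.

\begin{theorem}\label{generalthm}
Only finitely many points of $V^\circ\cap\Sigma(V)$ lie on special subvarieties of dimension less than $r$.
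\end{theorem}

\begin{remark}
We show in Proposition \ref{propgeneral} that $V^\circ=V$ for general complete intersections of large degree and any codimension. For these, Theorem \ref{generalthm} gives the whole conjecture in codimension two, and also for curves in $Y(1)^n$ and surfaces in $Y(1)^5$.

We do not prove the conjecture for every $V$ of codimension two. For instance, $V^\circ$ can be empty when $V$ is stable under a permutation of the coordinates. We discuss this limitation in \S\ref{section:beyond}.
\end{remark}

\subsection{Large Galois orbits and height bounds}

By work of Habegger--Pila \cite{HP16} and Pila--Tsimerman \cite{PT16}, the only missing ingredient of the Pila--Zannier strategy in $Y(1)^n$ is a lower bound for Galois orbits. Through the isogeny estimate of Masser--W\"ustholz \cite{MW90}, ours comes from the following height bound. It also applies to hypersurfaces, where the intersections are not unlikely.

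\begin{theorem}\label{heightboundintro}
There exist constants $c_0=c_0(V)$ and $c_1=c_1(n)$ such that every $s\in V^\circ\cap\Sigma(V)$ is algebraic and satisfies
$$h(s)\leq c_0[\Q(s):\Q]^{c_1}.$$
\end{theorem}

Theorem \ref{heightboundintro} rests in turn on a statement in which neither $V$ nor a height appears. For $\alpha,\beta\in\Qb$ let $\delta(\alpha,\beta)$ be the least degree of an isogeny between elliptic curves with $j$-invariants $\alpha$ and $\beta$, or $\infty$ if there is none.

\begin{theorem}\label{isogenythm}
There is an absolute constant $c$ with the following property. If $\alpha,\beta\in\Qb$ are isogenous and not CM, and $d=[\Q(\alpha,\beta):\Q]$, then there is $\sigma\in\operatorname{Gal}(\Qb/\Q)$ with
$$\delta(\sigma\alpha,\beta)\leq(2d)^c.$$
\end{theorem}

Thus an isogeny of very large degree can be traded for a Galois conjugation and an isogeny of small degree. Given $s\in\Sigma(V)$, we use this to find at most $2^n$ conjugates of $s$ that are tied to each other by modular relations of small level. There are enough of these relations to isolate the tuple of conjugates, and its height is then bounded by the arithmetic B\'ezout inequality.

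\subsubsection{Comparison with existing results}

The first height bounds of this kind, for asymmetric curves, were used by Habegger--Pila in \cite{HP12}. Daw--Orr \cite{DO25} and Daw--Orr--Papas \cite{DOP25} treated curves with suitable boundary points by the G-functions method of Bombieri \cite{Bom81} and Andr\'e \cite{And89}. Our starting point was the paper \cite{DP26} of Daw--Papas, which studies points isogenous to $E^3$ on curves in $\mathcal{A}_3$ and replaces the boundary assumption by the Lang--Trotter conjecture for pairs. More recently the Zilber--Pink conjecture has been proved for curves in $\mathcal{A}_2$ over $\Qb$ \cite{OAI26} and, by Papas, for all curves in $Y(1)^3$ \cite{Pap26}. The latter result contains the case $n=3$ of Theorem \ref{mainthmzp}. For varieties not defined over $\Qb$ see \cite{Pil17,Gen26}.

In these applications the G-functions are centered at a fixed point of the curve. A point of large height must be $v$-adically close to the center at some places, because the center is an ample divisor. This mechanism is lost when $\dim V>1$. Our G-functions are instead centered at a moving point of a modular curve, and $V$ plays no role until the last section.

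Theorem \ref{isogenythm} is a weak form of the conjectural polynomial version of Mazur's isogeny theorem, whose relevance to unlikely intersections is discussed in \cite{Pil17}. Like Mazur \cite{Maz78} and Merel \cite{Mer96}, we use quotients of $J_0(M)$ of rank zero. The idea of exploiting them through heights, without formal immersions, appears in work of Parent \cite{Par18}. Under a conjecture of Brumer, he bounds the height of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)$. We also use a version of Mumford's gap principle \cite{Mum65}, and Elkies' description of the Galois action on an isogeny class \cite{Elk04}.

\subsection{Outline of the paper}

In \S\ref{section:pairings} we estimate Green functions on $X_0(M)$ uniformly in $M$. It follows that the N\'eron--Tate pairing of two distinct points is never large and positive. In \S\ref{section:relations} we show, using a relation among values of G-functions, that under mild assumptions it is not large and negative either.

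In \S\ref{section:isogenies} we insert these two bounds into the functional equation of the $L$-functions of weight two and obtain Theorem \ref{isogenythm}. The remaining theorems are proved in \S\ref{section:heightbounds}, which uses only Theorem \ref{isogenythm} and the facts recalled in \S\ref{section:notation} and \S\ref{section:elimination}.

\subsection{Notation}\label{section:notation}

We write $h$ for the absolute logarithmic Weil height and $\Phi_m$ for the $m$-th modular polynomial. A sum $\sum_v$ over places means
$$\frac{1}{[F:\Q]}\sum_{p\leq\infty}\ \sum_{v:F\hookrightarrow\CC_p},$$
where $F$ is a number field containing the data. The letters $c$ and $C$ denote positive constants that may change from line to line. In \S\S\ref{section:pairings}--\ref{section:isogenies} all constants are absolute, except for indicated dependence on $\epsilon$.

For isogenous $\alpha,\beta$ with $d=[\Q(\alpha,\beta):\Q]$ we use the estimates
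\begin{align}
|h(\alpha)-h(\beta)|&\ll 1+\log\delta(\alpha,\beta),\label{eq:faltings}\\
\delta(\alpha,\beta)&\ll d^2\,(1+h(\alpha)+\log d)^2,\label{eq:mw}
\end{align}
for which see \cite[Theorem 1.1]{Paz19} and \cite[Th\'eor\`eme 1.4]{GR14}.

\section{Basics on height pairings}\label{section:pairings}

Throughout \S\S\ref{section:pairings}--\ref{section:isogenies}, $M$ is a multiple of $12$ and $X=X_0(M)$. We let $Y\subset X$ be the complement of the cusps, $w$ the Fricke involution, and $j'=j\circ w$. We write $\psi\geq M$ for the degree of $j$ and set $h(x)=h(j(x))$.

We put $e_v=\log M$ if $v$ is archimedean or divides $M$, and $e_v=0$ otherwise. Thus $\sum_ve_v\ll\log^2M$.

\subsection{Notation on Green functions}

For $\alpha\in\PP^1$ let $\xi_\alpha=\psi^{-1}j^*(\alpha)$. We identify $x\in X(\Qb)$ with the class of $x-\xi_\alpha$ in $J_0(M)(\Qb)\otimes\R$, which does not depend on $\alpha$. By the Manin--Drinfeld theorem the class of each cusp is zero.

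Let $(\ ,\ )_v$ be N\'eron's local symbol on disjoint divisors of degree zero, normalized by $(\divi f,D)_v=-\log|f(D)|_v$. The N\'eron--Tate pairing is $\langle\ ,\ \rangle=-\sum_v(\ ,\ )_v$, see \cite{Gro86}. Let
$$\ell_v(\alpha,\beta)=\log^+|\alpha|_v+\log^+|\beta|_v-\log|\alpha-\beta|_v,$$
extended to $\PP^1$ by continuity. For $x\neq y$ set
$$g_v(x,y)=(x-\xi_\alpha,y-\xi_\beta)_v+\frac{\ell_v(j(x),\beta)+\ell_v(\alpha,j(y))-\ell_v(\alpha,\beta)}{\psi}.$$
By the projection formula, $g_v$ is symmetric and independent of the auxiliary points $\alpha,\beta$. Summing over $v$ gives
\begin{equation}\label{eq:global}
\langle x,y\rangle=\frac{h(x)+h(y)}{\psi}-\sum_vg_v(x,y).
\end{equation}

The same definitions make sense on any curve over the $j$-line. If $\pi:X_1\to X_2$ is a morphism of such curves and $y\neq\pi(x)$, the projection formula gives
\begin{equation}\label{eq:trace}
\sum_{y_1\in\pi^*y}g_v^{X_1}(x,y_1)=g_v^{X_2}(\pi(x),y).
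\end{equation}

\subsection{A gap principle}

The factor $\psi^{-1}$ in the next lemma is essential for us.

\begin{lemma}\label{lemmalower}
For all $v$ and all $x\neq y$ we have $g_v(x,y)\geq-Ce_v/\psi$.
\end{lemma}

\begin{proof}
By \eqref{eq:trace} it suffices to treat the curve $X(M)$. In this proof $g_v$ and $\psi$ refer to that curve.

\emph{Finite places.} Let $v\mid p$. We use the regular model of $X(M)$ over $\Z[\zeta_M]$ of Katz--Mazur \cite{KM85}, which is finite over the $j$-line. If $p\nmid M$ it is smooth at $v$. Then $g_v(x,y)$ is the intersection number of $x$ and $y$, which is non-negative.

Suppose that $M=p^kM'$ with $k\geq1$ and $p\nmid M'$, so that $M'\geq3$. Let $\psi'$ be the degree of $j$ on $X(M')$. Then $\psi=\psi'p^{3k-2}(p^2-1)$. By \cite[Theorem 13.7.6]{KM85} the special fiber is reduced and has $m=p^{k-1}(p+1)$ geometric components $Z_i$, permuted transitively by $\SL_2(\Z/M)$. Each component passes through each of the $S=(p-1)\psi'/12$ supersingular points.

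Let $\nu=\log p/(p^{k-1}(p-1))$ be the valuation of a uniformizer. With intersection numbers normalized like the local symbol, we have $Z_i\cdot Z_l=-\nu\Lambda_{il}$. Here $\Lambda$ is the Laplacian of a weighted graph on $m$ vertices, any two of which are joined with weight at least $S$.

Extend scalars so that the points involved become sections. The model remains normal, because its special fiber is reduced. We may therefore compute the local symbol with Mumford's intersection theory on normal surfaces. The vector $\mathbf{p}_x=(\nu^{-1}\,x\cdot Z_i)_i$ has non-negative entries with sum $1$. By symmetry, the corresponding vector for $\xi_\alpha$ is $\mathbf{1}/m$. Adding the usual vertical correction, we get
$$g_v(x,y)=x\cdot y+\nu\,(\mathbf{p}_x-\mathbf{1}/m)^{T}\Lambda^{-1}(\mathbf{p}_y-\mathbf{1}/m),\qquad x\cdot y\geq0.$$

On vectors with sum zero, $\Lambda$ agrees with $\Lambda'+Sm\,\mathrm{Id}$, where $\Lambda'$ is again the Laplacian of a graph with non-negative weights. The matrix $(\Lambda'+Sm\,\mathrm{Id})^{-1}$ has non-negative entries and sends $\mathbf{1}$ to $\mathbf{1}/(Sm)$. Hence
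$$g_v(x,y)\geq-\frac{\nu}{Sm^2}=-\frac{12\,p\log p}{(p^2-1)\psi}.$$

\emph{Archimedean places.} We use positivity of the heat kernel, as in the argument of Elkies in \cite[Chapter VI]{Lan88}. The function $g_v$ is superharmonic in each variable outside $\{|j|=1\}$. By the minimum principle we may assume that $|j(x)|=|j(y)|=1$.

Let $K_t$ be the heat kernel of the hyperbolic surface $Y(M)$, whose volume is $\pi\psi/3$, and set
$$G(x,y)=2\pi\int_0^\infty\Big(K_t(x,y)-\frac{3}{\pi\psi}\Big)dt.$$
For a divisor $D$ of degree zero on $Y(M)$, the function $G(D,\cdot)$ is harmonic with logarithmic poles along $D$. It is square integrable, hence bounded at the cusps. So $G$ computes the local symbol. The sum of $G(x,\cdot)$ over a fiber of $j$ is the corresponding function of level one. Taking $\alpha=2$ and $\beta=3$, we find $g_v(x,y)=G(x,y)+O(1/\psi)$.

Now $K_1(x,x)$ and $K_1(y,y)$ are bounded by the kernel of level one, so they are $O(1)$. Selberg's bound $\lambda_1\geq3/16$ \cite{Sel65} gives $|K_t(x,y)-3/(\pi\psi)|\ll e^{-3t/16}$ for $t\geq1$. We use this for $t\geq6\log\psi$, and $K_t\geq0$ for smaller $t$. This yields $G(x,y)\geq-C\log\psi/\psi$.
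\end{proof}

\begin{cor}\label{corgap}
\begin{enumerate}
\item For distinct $x,y\in X(\Qb)$ we have
$$\langle x,y\rangle\leq\frac{h(x)+h(y)+C\log^2M}{\psi}.$$
\item There is a multiple $m_0$ of $12$ such that, whenever $m_0\mid M$ and $x\in Y(\Qb)$,
$$\langle x,x\rangle\geq\tfrac1{10}h(x)-C\log^2M.$$
\end{enumerate}
\end{cor}

\begin{proof}
The first part follows from \eqref{eq:global} and Lemma \ref{lemmalower}.

Let $g_0$ be the genus of $X_0(m_0)$ and $\psi_0$ the degree of $j$ on it. As $g_0/\psi_0\to1/12$ when $m_0\to\infty$, we may fix $m_0$ with $(2g_0-2)/\psi_0>1/10$. The map $\pi:X\to X_0(m_0)$ is unramified on $Y$. Hence $\pi^*\pi(x)=x+D$, where $D$ is a sum of fewer than $\psi/\psi_0$ points, each distinct from $x$ and with the same $j$-invariant. The first part gives
$$\langle\pi(x),\pi(x)\rangle=\langle x,x+D\rangle\leq\langle x,x\rangle+\frac{2h(x)}{\psi_0}+C\log^2M.$$
On the fixed curve $X_0(m_0)$ the left side is a height attached to a divisor of degree $2g_0$. It therefore equals $(2g_0/\psi_0+o(1))h(x)+O(1)$.
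\end{proof}

\subsection{$v$-adic proximity}

We next show that $g_v(x,y)$ is large only when $x$ and $y$ are close on the open curve $Y$, up to a contribution from the cusps. For $x\in Y$ put
$$\fc_v(x)=\sum_{z\text{ cusp}}\max\{g_v(x,z),0\}.$$
There are $O(M^{2/3})$ cusps, and their classes vanish. So \eqref{eq:global} and Lemma \ref{lemmalower} give
\begin{equation}\label{eq:cusps}
\sum_v\fc_v(x)\ll M^{-1/3}(h(x)+\log^2M).
\end{equation}

\begin{lemma}\label{lemmaproximity}
There is a constant $C$ with the following property. Let $x\neq y$ be points of $Y$ and assume that $m=g_v(x,y)-\fc_v(x)-Ce_v$ is positive. Then there are a $v$-adic analytic map $\varphi$ from the open unit disc to $Y$, and a point $\zeta$ with $|\zeta|\leq e^{-m}$, such that $\varphi(0)=x$ and $\varphi(\zeta)=y$.
\end{lemma}

\begin{proof}
We first choose a map $\pi:X\to X'$, an open disc $\mathcal{D}\subset X'$, and the component $U$ of $\pi^{-1}(\mathcal{D})$ containing $x$. There are two cases.

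\emph{(A) The point $x$ is near a cusp.} For finite $v$ this means $|j(x)|>1$. For archimedean $v$ it means that $j(x)=j(\tau)$ with $\im\tau>3$. Take $\pi=j$, and let $\mathcal{D}$ be the disc around $\infty$ given by $|j|>1$, respectively $\im\tau>2$. By the Tate uniformization, $U$ is a unit disc centered at a cusp. In a suitable coordinate $z$ on $U$, the map $\pi$ is $z\mapsto z^l$ with $l\leq M$.

\emph{(B) Otherwise.} Take $X'=X_0(4)$, identified with $\PP^1$ so that its cusps are $0,1,\infty$. The point $\pi(x)$ has distance at least $e^{-Ce_v}$ from these cusps. There is a disc $\mathcal{D}$ centered at $\pi(x)$, of radius at least $e^{-Ce_v}$, over which $\pi$ splits and on which $\log^+|j|\leq Ce_v$. This is clear for archimedean $v$. For finite $v\nmid M$ it holds because $Y\to Y_0(4)$ is finite \'etale over $\Z[1/M]$. For $v\mid p\mid M$ it follows from a theorem of Dwork--Robba \cite{DR79}: a finite \'etale cover of degree $e$ of the open unit disc splits over the disc of radius $(pe)^{-1}$.

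Let $g_U$ and $g_{\mathcal{D}}$ be the Green functions of these discs, extended by zero. In both cases we have on the fixed curve $X'$
\begin{equation}\label{eq:base}
g_v^{X'}(\pi(x),\cdot)\leq g_{\mathcal{D}}(\pi(x),\cdot)+Ce_v.
\end{equation}

In the definition of $g_v$ take $\alpha=0$ in case (A) and $\alpha=\infty$ in case (B). This shows that, on $U$, the function $g_v(x,\cdot)-g_U(x,\cdot)$ differs by $O(e_v/\psi)$ from a harmonic function. For finite $v$, a harmonic function on an open disc is constant, see \cite{Thu05}. Approaching the boundary of $U$ and using Lemma \ref{lemmalower}, we get
$$g_v(x,\cdot)-g_U(x,\cdot)\geq-Ce_v/\psi\quad\text{on }X.$$
The sum of $g_U(x,\cdot)$ over a fiber of $\pi$ is $g_{\mathcal{D}}(\pi(x),\cdot)$. By \eqref{eq:trace} and \eqref{eq:base}, the sum of $g_v(x,\cdot)-g_U(x,\cdot)$ over a fiber not containing $x$ is at most $Ce_v$. A fiber has at most $\psi$ points, so each term is $O(e_v)$. By continuity,
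$$g_v(x,y)\leq g_U(x,y)+Ce_v\quad\text{for all }y\neq x.$$

In particular $y\in U$ if $m>0$. In case (B) we let $\varphi$ parametrize $U$. In case (A) the lower bound above, applied at the center of $U$, gives $\fc_v(x)\geq-\log|z(x)|-Ce_v$. Hence
$$g_v(x,y)-\fc_v(x)\leq-\log|z(y)/z(x)-1|+Ce_v.$$
We define $\varphi$ by $z=z(x)(1+\zeta)$ if $v$ is finite, and by $z=z(x)(1+\zeta/M)$ otherwise.
\end{proof}

\section{Relations among values of G-functions}\label{section:relations}

We construct a single relation that holds at every place where two points of $Y$ are sufficiently close. Its shape does not depend on $M$.

\subsection{Background on elimination}\label{section:elimination}

A polynomial over $\Z$ has \emph{size} at most $B$ if its degree and the logarithms of the absolute values of its coefficients are at most $B$. A $\Q$-irreducible affine variety is \emph{$B$-bounded} if it has degree at most $B$ and its ideal is generated by polynomials of size at most $B$.

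We use the following standard facts. In them $B\geq2$, and $c$ depends only on the number of variables.
\begin{enumerate}
\item[(E1)] Each $\Q$-irreducible component of the zero set of polynomials of size at most $B$ is $B^c$-bounded.
\item[(E2)] If an ideal over $\Q$ has generators of size at most $B$, then its elements of degree at most $B$ are spanned by combinations of the generators with cofactors of size at most $B^c$.
\item[(E3)] If a coordinate takes finitely many values on a $B$-bounded variety, then these values have height at most $B^c$.
\end{enumerate}
For the degree bounds see \cite{Sei74,KL91}. The height bounds follow from the arithmetic B\'ezout inequality \cite{KPS01} and Cramer's rule. For (E1), note that in bounded degree the ideal of a component is cut out by evaluation at the points of its sections by linear spaces with small integer coefficients.

\subsection{The relation generator}

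For $u\in\PP^1\smallsetminus\{0,1,\infty\}$ let $\tau(u)$ be a local inverse of the uniformization by the upper half plane, and let $\dot\tau=u\,d\tau/du$. The expression
$$\mathcal{E}(u,t)=\frac{\big(\tau(u(1+t))-\tau(u)\big)^2}{\dot\tau(u(1+t))\,\dot\tau(u)}$$
is unchanged by M\"obius transformations of $\tau$. The Schwarzian derivative of $\tau$ with respect to $\log u$ is $u/(2(1-u)^2)$. So, with $a=u/(1-u)$, the series $\mathcal{E}$ is the square of the solution $\phi=t+O(t^2)$ of
$$\frac{d}{dt}\Big((1+t)\frac{d\phi}{dt}\Big)+\frac{a(1+a)}{4(1-at)^2}\,\phi=0.$$
This is a form of Legendre's equation, so $\phi$ is a G-function for algebraic $a$. We write $\mathcal{E}=t^2H(a,t)$ and set
$$\Psi=\frac{b^2H(a',bt)}{H(a,t)}=\sum_{k\geq0}\Psi_k(a,a',b)\,t^k.$$

The equation shows that the coefficient of $t^k$ in $\phi$ lies in $(4^kk!)^{-1}\Z[a]$ and has degree less than $k$. Hence $\Psi_k$ is a polynomial over $\Q$ of degree at most $2k+2$, whose denominators involve only primes $p\leq k+1$.

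Put $\varepsilon_v=C\log p/p$ for $v\mid p$ and $\varepsilon_v=C$ for $v\mid\infty$, with $C$ large. Then
\begin{equation}\label{eq:coeffs}
|\Psi_k(a,a',b)|_v\leq e^{k\varepsilon_v}\quad\text{whenever }|a|_v,|a'|_v,|b|_v\leq1,
\end{equation}
and the same bound holds for the coefficients of $H^{\pm1}$. For finite $v$ this follows from $\ord_p(k+1)!\leq k/(p-1)$, and for archimedean $v$ from Cauchy's inequality.

Let $\mathcal{U}$ be the set of the six functions on $X$ obtained from the isomorphisms $Y_0(4)\simeq\PP^1\smallsetminus\{0,1,\infty\}$. For $u\in\mathcal{U}$, the Legendre curve with parameter $u(x)$ is $2$-isogenous to the curve with invariant $j(x)$. Given $u\in\mathcal{U}$, $u'\in w^*\mathcal{U}$ and $x,y\in Y$, set
\begin{equation}\label{eq:coordinates}
\begin{gathered}
t=\frac{u(y)}{u(x)}-1,\qquad t'=\frac{u'(y)}{u'(x)}-1,\qquad a=\frac{u(x)}{1-u(x)},\qquad a'=\frac{u'(x)}{1-u'(x)},\\
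\kappa=\frac{d\log u'}{d\log u}(x)\cdot\frac{d\log u'}{d\log u}(y).
\end{gathered}
\end{equation}
As $u$ and $u'$ are unramified on $Y$, the number $\kappa$ is finite and non-zero.

\begin{lemma}\label{lemmarelation}
\begin{enumerate}
\item For fixed $x\in Y(\Qb)$, the following identity of functions of $y$ holds in the completed local ring at $x$:
\begin{equation}\label{eq:relation}
\kappa\,t^2H(a,t)=t'^2H(a',t').
\end{equation}
\item For $x,y\in Y(\Qb)$, the numbers \eqref{eq:coordinates} have height $O(h(x)+h(y)+\log M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may check the first part over $\CC$. The form $d\tau_1d\tau_2/(\tau_1-\tau_2)^2$ equals $d\log u(x)\,d\log u(y)/\mathcal{E}(u(x),t)$. It is invariant under $w:\tau\mapsto-1/(M\tau)$, which gives \eqref{eq:relation}.

For $t,t',a,a'$ the second part follows from \eqref{eq:faltings}. Let $\vartheta=M^{12}\Delta(M\tau)/\Delta(\tau)$. The sixth power of $d\log u'/d\log u$ is $M^{-6}\vartheta$ times a rational function of $u,u'$ that does not depend on $M$. The function $\vartheta$ is integral over $\Z[j]$, see \cite[Chapter 12]{Lan87}. Its conjugates are of the form $l^{12}\Delta((l\tau+i)/l')/\Delta(\tau)$ with $ll'=M$, and these have at most a simple pole in $q$. It follows that $|\vartheta|_v\leq\max\{1,|j|_v\}$ at finite places, and $|\vartheta|_v\leq M^C\max\{1,|j|_v\}$ at the others. Thus $h(\vartheta(x))\leq h(x)+C\log M$.
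\end{proof}

If $t\neq0$ and $b=t'/t$, then \eqref{eq:relation} reads $\kappa=\Psi$.

\subsection{Non-triviality}

We now regard $(t,a,a',b,\kappa)$ as coordinates on $\A^5$. We put $f=\kappa-\Psi$ and write $f_T$ for the truncation of $f$ modulo $t^T$. Define
$$u_1=\frac{a}{1+a},\qquad u_2=u_1(1+t),\qquad u_3=\frac{a'}{1+a'},\qquad u_4=u_3(1+bt),$$
and let $j_i$ be the $j$-invariant of the Legendre curve with parameter $u_i$.

A point is \emph{admissible} if $t\kappa\neq0$ and no $u_i$ equals $0$, $1$ or $\infty$. Let $W\subset\A^5$ be $\Q$-irreducible and contain an admissible point. We call $W$ \emph{degenerate} if $a$ takes only finitely many values on $W$, or if some $\Phi_m(j_1,j_3)$ or $\Phi_m(j_1,j_4)$ vanishes on $W$.

\begin{lemma}\label{lemmamultiplicity}
Assume that $W$ is not degenerate and has degree at most $B$. Let $Z$ be a prime divisor of the normalization of $W$ on which $t$ vanishes. Then $\ord_Zf\ll B^2$.
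\end{lemma}

\begin{proof}
We work over $\CC$. Cut $W$ by a very general linear space of codimension $\dim W-1$. We obtain a curve $\Gamma$ of degree at most $B$, whose lift to the normalization meets $Z$ at a smooth point $z_0$. On $\Gamma$ the function $j_1$ is non-constant and satisfies no modular relation with $j_3$ or $j_4$. Moreover, the general point of $\Gamma$ is admissible. It suffices to bound the order at $z_0$ of the analytic function
$$F=t^2H(a,t)f=\kappa\det(\varpi_1,\varpi_2)^2-\det(\varpi_3,\varpi_4)^2$$
on $\Gamma$. Here $\varpi_i$ is a branch of $\dot\tau(u_i)^{-1/2}\,(\tau(u_i),1)$, and we write $\tau_i=\tau(u_i)$.

We first show that $F\neq0$. The connected algebraic monodromy group of the four Legendre families on $\Gamma$ is a product of copies of $\SL_2$, one for each isogeny class of non-constant families. This follows, for instance, from the normality theorem in \cite{And92}. The copy attached to $j_1$ acts trivially on $\varpi_3$ and $\varpi_4$.

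If $F=0$, then all translates of $F$ under this copy vanish. At a general point near $z_0$, the non-zero number $\det(\varpi_1,\varpi_2)^2$ is then unchanged by every $g\in\SL_2(\CC)$. Either $g$ acts trivially on $\varpi_2$, or $\tau_2=\gamma\tau_1$ for a constant $\gamma\in\GL_2^+(\Q)$ and $g$ acts on $\varpi_2$ through $\gamma g\gamma^{-1}$. In the first case choose $g$ with $g\tau_1=\tau_2$. In the second choose $g$ so that $g\tau_1\in\PP^1(\CC)$ is fixed by $\gamma$. In both cases the translated determinant is zero, a contradiction.

The function $F$ continues to a multivalued holomorphic function on the smooth projective model of $\Gamma$, away from a set $S$ of $O(B)$ points. Its branches span a space of dimension $l\leq18$. At $z\in S$ they grow at most like the $m_z$-th power of the inverse of a local parameter, where $\sum m_z\ll B$.

Take the Wronskian of a basis of this space that contains $F$. It is a non-zero multivalued differential of degree $\binom l2$, with scalar monodromy and moderate growth. The real parts of its local exponents therefore sum to $\binom l2(2g(\Gamma)-2)\ll B^2$. They are non-negative outside $S$, and at least $-lm_z-\binom l2$ at $z\in S$. At $z_0$ the exponent is at least $\ord_{z_0}F-O(B)$. The lemma follows.
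\end{proof}

\subsection{A Hasse principle}

The next statement replaces the Andr\'e--Bombieri Hasse principle in our setting, where the center $a$ has large height. Its proof is in the tradition of Runge's method. For a fixed center, compare the interpolated Hasse principle used in \cite{OAI26,Pap26}.

\begin{prop}\label{prophasse}
There is a constant $c$ with the following property. Let $L\geq2$ and let $P\in\A^5(\Qb)$ be admissible. Assume that $h(a)$, $\delta(j_1,j_3)$ and $\delta(j_1,j_4)$ all exceed $L^c$ at $P$. Let $\mathcal{V}$ be a set of places at which
$$|a|_v,|a'|_v,|b|_v\leq1,\qquad|t|_v<e^{-2\varepsilon_v},\qquad f(P)=0\ \text{ $v$-adically}.$$
Then
\begin{equation}\label{eq:hasse}
\sum_{v\in\mathcal{V}}\big(-\log|t|_v-\varepsilon_v\big)\leq\frac{h(P)}{L}+L^c.
\end{equation}
\end{prop}

\begin{proof}
We begin by constructing an auxiliary polynomial.

\begin{claim}
Let $B\geq L$ and let $W\ni P$ be $B$-bounded and not degenerate. There are positive integers $D,T$ with $LD\leq T\leq B^c$, and a polynomial of degree at most $D$ that lies in $I(W)+(t^T,f_T)$ but not in $I(W)$.
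\end{claim}

\begin{proof}[Proof of the claim]
Let $k=\dim W\geq1$, let $\CO=\Q[W]$, and let $\tilde\CO$ be its normalization. Let $\mathcal{P}(D,T)$ be the image in $\tilde\CO/t^T\tilde\CO$ of the span of the elements $t^iA(a,a',b,\kappa)$ with $\deg A\leq D+2i$. We have
\begin{equation}\label{eq:hilbert}
\dim\mathcal{P}(D,T)\leq BT(D+2T+1)^{k-1}.
\end{equation}
Indeed, if $t\in\CO$ is algebraic over $\Q$, then it is a unit and $\mathcal{P}(D,T)=0$. Otherwise the polynomials in $a,a',b,\kappa$ of degree at most $D+2T$ generate a free $\Q[t]$-submodule of $\CO$. Its rank is a value of the Hilbert function of the generic fiber of $t$, which has dimension $k-1$ and degree at most $B$.

By Lemma \ref{lemmamultiplicity} and normality, there is an integer $\mu$ with $3L\leq\mu\ll B^2$ such that, for $g\in\tilde\CO$ and $T\geq\mu$,
$$f_Tg\in t^T\tilde\CO\quad\Longrightarrow\quad g\in t^{T-\mu}\tilde\CO.$$
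Put $p_i=\dim\mathcal{P}(2i,\mu i)$. Multiplication by $f$ maps $\mathcal{P}(2i-2,\mu i)$ to $\mathcal{P}(2i,\mu i)$. By the choice of $\mu$ its rank is at least $p_{i-1}$. So its cokernel has dimension at most $p_i-p_{i-1}$.

By \eqref{eq:hilbert} we have $p_i\leq B^{c'}i^k$ for some constant $c'\geq1$. Let $I$ be the least integer exceeding $k!\,B^{c'}$. There is $i$ with $I<i\leq2I$ and
$$p_i-p_{i-1}\leq\frac{B^{c'}(2I)^k}{I}<\frac{(2I)^k}{k!}.$$
The polynomials of degree at most $2i$ span a subspace of $\CO$ of dimension at least $(2I)^k/k!$. Hence some non-zero $g$ in this subspace lies in $f_T\CO+t^T\tilde\CO$, where $T=\mu i$.

Finally, there is a non-zero $g_0\in\CO$ of degree at most $B$ with $g_0\tilde\CO\subset\CO$. To find it, project $W$ linearly, finitely and birationally onto a hypersurface, and take a partial derivative of the equation. The product $g_0g$ has the required properties, with $D=3i$.
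\end{proof}

The polynomial $f_T$ has a non-zero integer multiple of size at most $(2T)^c$. By (E2) we may therefore choose the polynomial $Q$ of the claim so that
$$Q\equiv A_1t^T+A_2f_T\pmod{I(W)},$$
where $Q,A_1,A_2$ have size at most $B^c$.

Let $v\in\mathcal{V}$. By \eqref{eq:coeffs} the coordinates of $P$ have absolute value at most $1$, and $|f_T(P)|_v\leq(|t|_ve^{\varepsilon_v})^T$, in both cases up to a factor $2$ if $v$ is archimedean. If $Q(P)\neq0$, the product formula gives
$$T\sum_{v\in\mathcal{V}}\big(-\log|t|_v-\varepsilon_v\big)\leq Dh(P)+B^c.$$
This is \eqref{eq:hasse} with $B^c$ in place of $L^c$. If $Q(P)=0$, then by (E1) the point $P$ lies on a $B^c$-bounded variety of smaller dimension.

Start with $W=\A^5$ and $B=L$, and repeat this step at most five times. We either obtain \eqref{eq:hasse} or reach a degenerate $L^c$-bounded variety $W\ni P$, since varieties of dimension zero are degenerate. If $a$ takes finitely many values on $W$, then $h(a)\leq L^c$ by (E3). Otherwise the plane curve $\Phi_m=0$ is dominated by $W$ through $(j_1,j_3)$ or $(j_1,j_4)$. Comparing degrees gives $m\ll\deg W$. Both possibilities contradict the hypotheses once $c$ is large enough.
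\end{proof}

\subsection{A lower bound for the pairing}

\begin{prop}\label{proporthogonal}
There is a constant $c$ with the following property. Let $L\geq2$, and let $x\neq y$ be non-CM points of $Y(\Qb)$ of degree at most $M$. Assume that
$$h(x)\geq(L\log M)^c,\qquad h(y)\leq2h(x),$$
and that $M$, $\delta(j(x),j'(y))$ and $\delta(j'(x),j(y))$ all exceed $L^c$. Then
$$\langle x,y\rangle\geq-C\,h(x)/L.$$
\end{prop}

\begin{proof}
By \eqref{eq:global} it suffices to prove that $\sum_vg_v(x,y)\leq Ch(x)/L$.

For each $v$ choose $u\in\mathcal{U}$ and $u'\in w^*\mathcal{U}$ with $|u(x)|_v$ and $|u'(x)|_v$ minimal, and form the numbers \eqref{eq:coordinates}. Then $u(x),u'(x),a,a'$ have absolute value at most $1$. Since $x$ is not CM, it is determined by $j(x)$ and $j'(x)$. So $t$ and $t'$ are not both zero.

Put $l_v=\log(1-\log|u(x)u'(x)|_v)$ for archimedean $v$ and $l_v=0$ otherwise. For a large constant $C$ set
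$$m_v=g_v(x,y)-\fc_v(x)-Ce_v-l_v.$$
By concavity $\sum_vl_v\ll\log h(x)$. In view of \eqref{eq:cusps}, it remains to bound the sum of the positive $m_v$.

Suppose that $m_v>0$, and take $\varphi$ and $\zeta$ from Lemma \ref{lemmaproximity}. Through $\varphi$ we view $t$ and $t'$ as analytic functions on the unit disc that vanish at $0$. On the closed disc of radius $|\zeta|$ we have
\begin{equation}\label{eq:small}
|t|_v,\ |t'|_v\leq e^{-m_v}.
\end{equation}
For finite $v$ this holds because $1+t$ and $1+t'$ have no zeros, so that their Taylor coefficients are integral. For archimedean $v$, the Schwarz--Pick lemma shows that $u\circ\varphi$ stays within hyperbolic distance $O(|\zeta|)$ of $u(x)$. In that region $|d\log u|$ is $O(1-\log|u(x)|)$ times the hyperbolic length element. The same applies to $u'$.

Consider first the places with $m_v>2\varepsilon_v$. By \eqref{eq:small}, both sides of \eqref{eq:relation} converge on the closed disc of radius $|\zeta|$. So \eqref{eq:relation} holds $v$-adically at $y$. If $|t'|_v\leq|t|_v$, we attach to $v$ the admissible point $P=(t,a,a',t'/t,\kappa)$. Otherwise we attach $P=(t',a',a,t/t',\kappa^{-1})$.

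At most $72$ points $P$ arise, each of height $O(h(x))$ by Lemma \ref{lemmarelation}. They satisfy the hypotheses of Proposition \ref{prophasse}, by \eqref{eq:faltings} and because $\delta(j(x),j'(x))=M$. Therefore
$$\sum_{m_v>2\varepsilon_v}(m_v-\varepsilon_v)\ll h(x)/L.$$

It is now enough to bound $\sum_{m_v>0}\varepsilon_v$. The archimedean places and the primes $p\leq M^3$ contribute $O(\log M)$. Let $v\mid p>M^3$ with $m_v>0$, and let $t_0$ be a non-zero element of $\{t,t'\}$. We have $|t_0|_v<1$, and $t_0$ has degree at most $M^2$. Thus $-\log|t_0|_v\geq M^{-2}\log p$, and so $\varepsilon_v\ll M^{-1}\log|t_0|_v^{-1}$. These places contribute $O(h(x)/M)$.
\end{proof}

\section{Isogenies and Galois conjugates}\label{section:isogenies}

\subsection{A relation among Hecke operators}

Let $R\subset M_2(\Z)$ be the order of matrices whose lower left entry is divisible by $M$, and let $R_m$ be the set of its elements of determinant $m$. For every $m\geq1$, including those not prime to $M$, we define an effective correspondence on $X$ by
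$$T_m(\tau)=\sum_{\gamma\in\Gamma_0(M)\backslash R_m}\gamma\tau.$$
It is defined over $\Q$ and sends cusps to cusps, so it is compatible with our identification of points with divisor classes. It is self-adjoint, because $R$ is stable under taking adjugates. The matrix $w=\left(\begin{smallmatrix}0&-1\\M&0\end{smallmatrix}\right)$ normalizes $R$. Hence $T_m$ commutes with $w$, and
\begin{equation}\label{eq:heckedistance}
\delta(j(x),j(y))\leq m,\qquad\delta(j'(x),j'(y))\leq m\qquad\text{for }y\in T_mx.
\end{equation}

\begin{lemma}\label{lemmadegree}
We have $\deg T_m\ll_\epsilon m^{1+\epsilon}$, uniformly in $M$.
\end{lemma}

\begin{proof}
We count the left ideals $R\gamma$ with $\gamma\in R_m$. Each contains $mR$, and $R\gamma/mR$ has $m^2$ elements, all of determinant $0$ modulo $m$. A proportion at least $\prod_{p\mid m}(1-1/p)^2$ of these generate the ideal, since at least this proportion of $R/mR$ consists of units.

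On the other hand, a congruence $xy\equiv l\pmod m$ has at most $\sum_{x\bmod m}\gcd(x,m)\ll_\epsilon m^{1+\epsilon}$ solutions. So $R/mR$ has $O_\epsilon(m^{3+\epsilon})$ elements of determinant $0$.
\end{proof}

\begin{prop}\label{prophecke}
For every $z\in J_0(M)(\Q)\otimes\R$ and every $A>0$,
\begin{equation}\label{eq:hecke}
\sum_{m\geq1}\frac{e^{-2\pi m/A}}{m}\langle z,T_mz\rangle=\sum_{m\geq1}\frac{e^{-2\pi mA/M}}{m}\langle z,wT_mz\rangle.
\end{equation}
\end{prop}

\begin{proof}
Let $F$ be a newform of weight two and level dividing $M$, and let $S_F\subset S_2(\Gamma_0(M))$ be its isotypic subspace. Consider the Dirichlet series $Z(s)=\sum_mT_mm^{-s}$ with values in $\End(S_F)$.

Its matrix entries are the finite parts of the Godement--Jacquet zeta integrals of the characteristic function of $\hat R=R\otimes\hat\Z$. The dual of $R$ for the trace form is $w^{-1}R$, and $R$ has index $M$ in $M_2(\Z)$. So the Fourier transform of this function is $M^{-1}$ times the characteristic function of $w^{-1}\hat R$. By \cite[Theorems 3.3 and 13.8]{GJ72}, $Z(s)$ is $L(F,s)$ times a Dirichlet polynomial, and
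$$\Lambda(s)=M^{s/2}(2\pi)^{-s}\Gamma(s)Z(s)\quad\text{satisfies}\quad\Lambda(s)=-w\Lambda(2-s).$$
The sign is the archimedean root number in weight two. When $F$ has level $M$, this is Hecke's functional equation.

Shifting the contour in $\frac1{2\pi i}\int\Gamma(s)(A/2\pi)^sZ(1+s)\,ds$ gives
$$\sum_m\frac{e^{-2\pi m/A}}{m}T_m-\sum_m\frac{e^{-2\pi mA/M}}{m}wT_m=Z(1)\quad\text{on }S_F.$$
The left side is an element of $\End_\Q(J_0(M))\otimes\R$, and this algebra acts faithfully on cusp forms.

If $L(F,1)\neq0$, the corresponding isotypic factor of $J_0(M)$ has finitely many rational points. This is the theorem of Kolyvagin--Logachev \cite{KoL89}, see also \cite[Corollary 14.3]{Kat04}. On every other isotypic factor, all the newforms involved have $L(F,1)=0$, so the left side vanishes there. Hence it annihilates $z$.
\end{proof}

\subsection{Proof of Theorem \ref{isogenythm}}

We apply \eqref{eq:hecke} with $A$ a small power of $M$. The left side is then short enough to be controlled by Proposition \ref{proporthogonal}. The right side is long, but for it we need only an upper bound, which the gap principle provides.

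Replace $\alpha$ by a conjugate for which $N=\delta(\alpha,\beta)$ is minimal. The degree of $\Q(\alpha,\beta)$ is now at most $d^2$. Set $M=m_0N$, with $m_0$ as in Corollary \ref{corgap}. Fix a small absolute constant $\theta>0$ and put $A=M^\theta$ and $L=A^4$. We assume that $M$ is large and that $d\leq M^{\theta/5}$, and we derive a contradiction.

Enlarge the kernel of the cyclic isogeny from $\alpha$ to $\beta$ to a cyclic group of order $M$. This gives $x\in Y(\Qb)$ with $j(x)=\alpha$ and $\delta(j'(x),\beta)=m_0$. Let $x_1,\ldots,x_k$ be the conjugates of $x$. Since $x$ is determined by $j(x)$ and $j'(x)$, we have $k\ll d^2$, and so $k\leq A^{1/2}$. By the minimality of $N$,
\begin{equation}\label{eq:far}
\delta(j(x_i),j'(x_l))\geq N/m_0\quad\text{for all }i,l.
\end{equation}

Write $h=h(x)$ and $\eta=\langle x_i,x_i\rangle$, which does not depend on $i$. By \eqref{eq:mw} we have $h\geq M^{1/3}$, and Corollary \ref{corgap} gives $\eta\geq h/11$. We take $z=x_1+\cdots+x_k$.

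\emph{The left side of \eqref{eq:hecke}.} Let $m\leq A^2$ and $y\in T_mx_l$. If $y=x_i$, then $\langle x_i,y\rangle=\eta>0$. Otherwise Proposition \ref{proporthogonal} applies to $(x_i,y)$ when $\theta$ is small enough, by \eqref{eq:faltings}, \eqref{eq:heckedistance}, \eqref{eq:far} and Lemma \ref{lemmadegree}. The terms with $m\leq A^2$ therefore contribute at least
$$e^{-2\pi/A}k\eta-O(k^2A^3h/L).$$
The eigenvalues of $T_m$ on cusp forms are bounded by $\deg T_m$. As $T_m$ is self-adjoint, this gives $|\langle z,T_mz\rangle|\leq k^2\eta\deg T_m$. So the terms with $m>A^2$ contribute $O(e^{-A}k^2\eta)$. Altogether the left side is at least $k\eta/2$.

\emph{The right side of \eqref{eq:hecke}.} Let $y\in wT_mx_l$. If $y\neq x_i$, then Corollary \ref{corgap} and \eqref{eq:faltings} give $\langle x_i,y\rangle\leq C(h+\log m)/M$. By Lemma \ref{lemmadegree} these pairs contribute at most
$$C_\epsilon\frac{k^2h}{M}\sum_{m\geq1}m^\epsilon e^{-2\pi mA/M}\ll_\epsilon\frac{k^2hM^\epsilon}{A}.$$

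It remains to consider the pairs with $y=x_i$. Fix $i,l$ and lifts $\tau_i,\tau_l$ to the upper half plane. Each relevant coset has a representative $\gamma\in R$ with $w\gamma\tau_l=\tau_i$. As $\tau_l$ is not a CM point, these matrices are the integer multiples of a single $\gamma_0\in R$. We have $j(x_i)=j'(\gamma_0\tau_l)$. So \eqref{eq:heckedistance} and \eqref{eq:far} give $\det\gamma_0\geq N/m_0$. These pairs thus contribute $O(k^2\eta/N)$ in total.

Taking $\epsilon=\theta/4$, we find that the right side is at most $Ck\eta A^{-1/4}$. For large $M$ this contradicts the lower bound for the left side.\qed

\section{Height bounds and applications}\label{section:heightbounds}

We return to the subvariety $V\subset Y(1)^n$ of codimension $r$. From now on exponents $c$ may depend on $n$, and implied constants may depend on $V$. The collection of anomalous tuples is stable under $\operatorname{Aut}(\CC)$. So no conjugate of a point of $V^\circ$ lies on a member of an anomalous tuple.

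\subsection{A bounded set of conjugates}

Applying Theorem \ref{isogenythm} repeatedly could produce an unbounded number of conjugates. The next lemma shows that a bounded set of them already closes up.

\begin{lemma}\label{lemmacube}
Let $\alpha_1,\ldots,\alpha_m$ be pairwise isogenous non-CM $j$-invariants in a number field of degree $d$. There exist a set $O\subset\Qb$ with at most $2^m$ elements, permutations $\pi_1,\ldots,\pi_m$ of $O$, and elements $\sigma_o\in\operatorname{Gal}(\Qb/\Q)$ indexed by $o\in O$, such that
\begin{enumerate}
\item the numbers $\sigma_o\alpha_1$ are pairwise distinct, and
\item $\delta(\sigma_o\alpha_i,\pi_i(o))\leq(2d)^c$ for all $o$ and $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the construction of \cite{Elk04}. The isogeny class of $\alpha_1$ is the restricted product, over all primes $p$, of the vertex sets of the $p$-isogeny trees. Its stabilizer $G\subset\operatorname{Gal}(\Qb/\Q)$ acts on each tree. The image of the finite set $G\alpha_1$ in the $p$-th tree has a center, which is a vertex or an edge. Let $\mathcal{C}_p$ consist of this vertex, or of the two ends of this edge. For almost all $p$ it consists of the image of $\alpha_1$ alone.

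The set $\mathcal{C}=\prod_p\mathcal{C}_p$ is finite, and $G$ acts on it through an elementary abelian $2$-group. Let $\beta$ be the unique point of $\mathcal{C}$ nearest to $\alpha_1$. Any automorphism fixing $\alpha_1$ lies in $G$ and fixes $\beta$. Hence $\beta\in\Q(\alpha_1)$.

By Theorem \ref{isogenythm} there are automorphisms $\rho_i$ with $\delta(\rho_i\beta,\alpha_i)\leq(2d)^c$, and these necessarily lie in $G$. Let $G'$ be the group they generate and let $O=G'\beta$. Then $|O|\leq2^m$. Let $\pi_i$ be the permutation of $O$ induced by $\rho_i$, and choose $\sigma_o\in G'$ with $\sigma_o\beta=o$.

The first assertion holds because $\beta\in\Q(\alpha_1)$. Since the action on $\mathcal{C}$ is abelian, we have $\sigma_o\rho_i\beta=\rho_i\sigma_o\beta=\pi_i(o)$. This gives the second.
\end{proof}

\subsection{The height bound}

\begin{proof}[Proof of Theorem \ref{heightboundintro}]
Let $s\in V^\circ\cap\Sigma(V)$. After renumbering, $s_1,\ldots,s_m$ are non-CM and pairwise isogenous, while $s_{m+1},\ldots,s_{n-r+1}$ are CM. There are $r-1$ further coordinates. Thus $s$ lies on a special subvariety $S$ of dimension at most $r$. A curve in $V\cap S$ would be anomalous, with $k=1$. So $s$ is isolated in $V\cap S$, and in particular it is algebraic.

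Put $d=[\Q(s):\Q]$. By Siegel's lower bound for class numbers, the CM coordinates have discriminant $O(d^3)$. Their minimal polynomials therefore have size $O(d^c)$. If $m=0$, the theorem follows at once from (E1) and (E3).

Assume that $m\geq1$ and apply Lemma \ref{lemmacube} to $s_1,\ldots,s_m$. Put $N_{o,i}=\delta(\sigma_os_i,\pi_i(o))$. Let $\mathcal{Z}$ be the set of points $\big((t_o)_o,(x_o)_o\big)\in Y(1)^O\times\hat V^O$ such that, for all $o\in O$,
\begin{enumerate}
\item $\Phi_{N_{o,i}}(x_{o,i},t_{\pi_i(o)})=0$ for $1\leq i\leq m$, and
\item $x_{o,i}$ is a conjugate of $s_i$ for $m<i\leq n-r+1$.
\end{enumerate}
The polynomial $\Phi_N$ has size $O(N^2)$. Hence $\mathcal{Z}$ is defined over $\Q$ by polynomials of size $O(d^c)$ in at most $2^n(n+1)$ variables. It contains the point $P$ given by $t_o=o$ and $x_o=\sigma_os$. By (E1) and (E3) it suffices to show that $P$ is isolated in $\mathcal{Z}$.

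Suppose that $P$ lies on an irreducible curve $\Gamma\subset\mathcal{Z}$. The maps $x_o:\Gamma\to\hat V$ are pairwise distinct, because their values at $P$ are. Let $k$ be the number of non-constant ones. If $t_{\pi_1(o)}$ is non-constant on $\Gamma$, then so is $x_{o,1}$. As $\pi_1$ is a permutation, at most $k$ of the functions $t_o$ are non-constant. In particular $k\geq1$.

Now consider the non-constant coordinates of the $k$ non-constant maps. Those of index $i\leq m$ are modularly related to non-constant functions $t_o$, so they fall into at most $k$ classes. There are at most $(r-1)k$ others. The rank is therefore at most $rk$, and the tuple is anomalous. Its members pass through conjugates of $s$, which contradicts $s\in V^\circ$.
\end{proof}

\subsection{Point counting}

\begin{proof}[Proof of Theorem \ref{generalthm}]
We follow Habegger--Pila \cite{HP16}. Suppose that there are infinitely many points $s$ as in the theorem. By Theorem \ref{heightboundintro} and Northcott's theorem, their degrees $d$ are unbounded.

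Passing to a subsequence, we may assume that the set of CM coordinates is the same for all $s$. We may also assume that the other coordinates are partitioned into isogeny classes in the same way. There are at most $r-1$ classes. Choose one index in each class, and write $i^*$ for the chosen index in the class of $i$.

By Theorem \ref{heightboundintro} and \eqref{eq:mw} we have $\delta(s_i,s_{i^*})\ll d^c$. The CM coordinates have discriminant $O(d^3)$.

Let $\mathcal{F}$ be the standard fundamental domain for $\SL_2(\Z)$. Consider the set $\mathcal{X}$ of pairs $(g,\tau)$ where $\tau\in\mathcal{F}^n$ satisfies $j(\tau)\in V$, and where $g=(g_1,\ldots,g_n)$ is as follows. For a CM index, $g_i=\tau_i\in\R^2$. For any other index, $g_i\in\GL_2^+(\R)$ and $\tau_i=g_i\tau_{i^*}$. The set $\mathcal{X}$ is definable in $\R_{\mathrm{an},\exp}$.

The conjugates of $s$ over a field of definition of $V$ give $\gg d$ points of $\mathcal{X}$ with distinct $\tau$. At these points the coordinates of $g$ can be taken of degree at most $2$ and multiplicative height $O(d^c)$, see \cite[Lemma 5.2]{HP12} and \cite[\S5]{Pil11}.

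For large $d$ we apply the version of the Pila--Wilkie theorem in \cite[Corollary 7.2]{HP16}. It gives a continuous definable path in $\mathcal{X}$ along which $g$ is semi-algebraic and $\tau$ is non-constant, and which starts above a conjugate $s'$ of $s$. Along the path, $\tau$ is determined by $g$ and at most $r-1$ of its own coordinates. So $\tau$ stays in a complex algebraic set $\mathcal{Y}$ of dimension at most $r$.

It follows that $\mathcal{Y}\cap j^{-1}(V)$ contains an irreducible analytic germ of positive dimension through a point above $s'$. Let $V'\subset V$ be the Zariski closure of its image, and let $\rho$ be the rank of $V'$. The Ax--Schanuel theorem \cite{PT16}, applied inside the smallest weakly special subvariety containing $V'$, gives $\dim\mathcal{Y}+\dim V'\geq\rho+1$. Thus
$$\rho-\dim V'\leq r-1.$$

If $\dim V'>1$, fix a non-constant coordinate at its value at $s'$ and take a component through $s'$. The dimension drops by one and the rank by at least one, so the inequality persists. In the end we obtain a curve in $V$ through $s'$ of rank at most $r$. This contradicts $s\in V^\circ$.
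\end{proof}

\subsection{General complete intersections}

The modular relations in Definition \ref{defanomalous} have unbounded level. To obtain a Zariski open condition, we replace them by a single differential equation.

\begin{prop}\label{propgeneral}
Let $K$ be a number field and $1\leq r<n$. Let $V\subset Y(1)^n$ be defined by $r$ general polynomials over $K$ of given degrees, each at least $4^{n+1}n$. Then $V$ is irreducible of codimension $r$, and $V^\circ=V(\CC)$.
\end{prop}

\begin{proof}
The first assertion is Bertini's theorem. Let $e=[K:\Q]$. A point of $\mathcal{B}^e$ defines varieties $V_1,\ldots,V_e$. Suppose that their union admits an anomalous tuple $\gamma_1,\ldots,\gamma_k$, of rank $\rho\leq rk$.

There are finitely many possibilities for the following data, which we fix: the number $k$, the variety $V_l$ to which each $\gamma_i$ maps, the set of constant coordinates, and the partition of the other coordinates into $\rho$ classes.

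Choose a general point of $\Gamma$. There the $\gamma_i$ take distinct values, and every non-constant coordinate is unramified and different from $0$ and $1728$. Use one of these coordinates, minus its value, as a local parameter $t$.

If $y=j(\tau)$ is a non-constant coordinate, then the Schwarzian derivative of $\tau$ is
$$\{\tau,t\}=\{y,t\}+\frac{y^2-1968y+2654208}{2y^2(y-1728)^2}\Big(\frac{dy}{dt}\Big)^2.$$
The left side is the same for any two modularly related coordinates, whatever the level. So the $m$-jet of a coordinate is a rational function of its own $2$-jet and of the $m$-jet of any other coordinate in its class. One class contains the coordinate defining $t$. Hence the $m$-jet of $(\gamma_1,\ldots,\gamma_k)$ lies in a constructible set $\mathcal{J}$, depending only on the fixed data, with
$$\dim\mathcal{J}\leq3nk+(\rho-1)m.$$

Take $m=3nk$. We may assume that each point of $\mathcal{J}$ consists of immersed jets at $k$ distinct points. These form a subscheme of $\A^n$ of length $k(m+1)\leq4^{n+1}n$, which imposes independent conditions on polynomials of the given degrees. Requiring the jets to lie on the prescribed varieties therefore imposes $rk(m+1)$ independent linear conditions on $\mathcal{B}^e$. Since
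$$\dim\mathcal{J}\leq m+(rk-1)m<rk(m+1),$$
the points of $\mathcal{B}^e$ that admit an anomalous tuple lie in a proper closed subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthmzp}]
Here $r=2$, and every point of $V$ on a special curve belongs to $\Sigma(V)$. By Proposition \ref{propgeneral} and Theorem \ref{generalthm} there are finitely many such points. They include all atypical points.

Suppose that $V'\subset V\cap S$ is atypical of positive dimension, so that $\dim V'\geq\dim S-1$. Set a non-constant coordinate on $V'$ equal to a singular modulus. For all but finitely many choices, this gives an atypical subvariety of dimension $\dim V'-1$. Repeating the process produces infinitely many atypical points, a contradiction.
\end{proof}

The same proof applies when $r=n-1$ and when $(n,r)=(5,3)$. In both cases every point of $V$ on a special subvariety of dimension less than $r$ belongs to $\Sigma(V)$.

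\subsection{Beyond Theorem \ref{mainthmzp}}\label{section:beyond}

Our method leaves two kinds of cases open.

The first comes from the conjugation $\sigma$ in Theorem \ref{isogenythm}. If the Galois orbit of $x$ is stable under $w$, then \eqref{eq:hecke} is forced by the sign of the functional equation and carries no information. Removing $\sigma$ would prove Elkies' boundedness conjecture for $\Q$-curves \cite{Elk04}. This is why symmetric subvarieties escape our argument. It is also why we obtain nothing about the points isogenous to $E^3$ studied in \cite{DP26}: in $\mathcal{A}_3$, a conjugation moving $E$ within its isogeny class does not appear to impose an algebraic condition of small degree.

The second comes from points with several small isogeny classes of coordinates, such as three isogenous pairs on a surface in $Y(1)^6$. Each pair supplies its own conjugation, but we know of no reason for these to commute. An analogue of Lemma \ref{lemmacube} for several isogeny classes at once would give the Zilber--Pink conjecture for general complete intersections of large degree in every codimension.

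\begin{thebibliography}{BMZ07}

\bibitem[And89]{And89} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.

\bibitem[And92]{And92} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).

\bibitem[Bom81]{Bom81} E. Bombieri, On G-functions, in \emph{Recent progress in analytic number theory}, Vol. 2, Academic Press, 1981.

\bibitem[BMZ07]{BMZ07} E. Bombieri, D. Masser and U. Zannier, Anomalous subvarieties---structure theorems and applications, \emph{Int. Math. Res. Not.} (2007).

\bibitem[DO25]{DO25} C. Daw and M. Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, \emph{Duke Math. J.} (2025).

\bibitem[DOP25]{DOP25} C. Daw, M. Orr and G. Papas, Some new cases of Zilber--Pink in $Y(1)^3$, preprint, 2025.

\bibitem[DP26]{DP26} C. Daw and G. Papas, Lang--Trotter phenomena and unlikely intersections, arXiv:2605.00759.

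\bibitem[DR79]{DR79} B. Dwork and P. Robba, On natural radii of $p$-adic convergence, \emph{Trans. Amer. Math. Soc.} 256 (1979).

\bibitem[Elk04]{Elk04} N. Elkies, On elliptic $K$-curves, in \emph{Modular curves and abelian varieties}, Progr. Math. 224, Birkh\"auser, 2004.

\bibitem[GR14]{GR14} \'E. Gaudron and G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, \emph{Comment. Math. Helv.} 89 (2014).

\bibitem[Gen26]{Gen26} \emph{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.

\bibitem[GJ72]{GJ72} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem[Gro86]{Gro86} B. Gross, Local heights on curves, in \emph{Arithmetic geometry}, Springer, 1986.

\bibitem[HP12]{HP12} P. Habegger and J. Pila, Some unlikely intersections beyond Andr\'e--Oort, \emph{Compos. Math.} 148 (2012).

\bibitem[HP16]{HP16} P. Habegger and J. Pila, O-minimality and certain atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

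\bibitem[Kat04]{Kat04} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004).

\bibitem[KM85]{KM85} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem[KoL89]{KoL89} V. Kolyvagin and D. Logachev, Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties, \emph{Algebra i Analiz} 1 (1989).

\bibitem[KL91]{KL91} T. Krick and A. Logar, An algorithm for the computation of the radical of an ideal in the ring of polynomials, in \emph{AAECC-9}, Lecture Notes in Comput. Sci. 539, Springer, 1991.

\bibitem[KPS01]{KPS01} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, \emph{Duke Math. J.} 109 (2001).

\bibitem[Lan87]{Lan87} S. Lang, \emph{Elliptic functions}, 2nd ed., Springer, 1987.

\bibitem[Lan88]{Lan88} S. Lang, \emph{Introduction to Arakelov theory}, Springer, 1988.

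\bibitem[MW90]{MW90} D. Masser and G. W\"ustholz, Estimating isogenies on elliptic curves, \emph{Invent. Math.} 100 (1990).

\bibitem[Maz78]{Maz78} B. Mazur, Rational isogenies of prime degree, \emph{Invent. Math.} 44 (1978).

\bibitem[Mer96]{Mer96} L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, \emph{Invent. Math.} 124 (1996).

\bibitem[Mum65]{Mum65} D. Mumford, A remark on Mordell's conjecture, \emph{Amer. J. Math.} 87 (1965).

\bibitem[OAI26]{OAI26} OpenAI, \emph{The $E\times\mathrm{CM}$ component of Zilber--Pink for curves in $\mathcal{A}_2$}; \emph{Quaternionic division points on curves in the Siegel threefold}; \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal{A}_2$}, preprints, 2026, \url{github.com/openai/math}.

\bibitem[Pap26]{Pap26} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem[Par18]{Par18} P. Parent, Heights on squares of modular curves, with an appendix by P. Autissier, \emph{Algebra Number Theory} 12 (2018).

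\bibitem[Paz19]{Paz19} F. Pazuki, Modular invariants and isogenies, \emph{Int. J. Number Theory} 15 (2019).

\bibitem[Pil11]{Pil11} J. Pila, O-minimality and the Andr\'e--Oort conjecture for $\mathbb{C}^n$, \emph{Ann. of Math.} 173 (2011).

\bibitem[Pil17]{Pil17} J. Pila, On a modular Fermat equation, \emph{Comment. Math. Helv.} 92 (2017).

\bibitem[PT16]{PT16} J. Pila and J. Tsimerman, Ax--Schanuel for the $j$-function, \emph{Duke Math. J.} 165 (2016).

\bibitem[Sei74]{Sei74} A. Seidenberg, Constructions in algebra, \emph{Trans. Amer. Math. Soc.} 197 (1974).

\bibitem[Sel65]{Sel65} A. Selberg, On the estimation of Fourier coefficients of modular forms, \emph{Proc. Sympos. Pure Math.} 8 (1965).

\bibitem[Thu05]{Thu05} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.

\end{thebibliography}

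\end{document}
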